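\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}

\title{Boundary data do not determine interacting fields\\ on asymptotically AdS spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The leading and subleading boundary values of a field on an asymptotically AdS space fix it as a formal series. We prove that for interacting fields they do not fix the field itself. On the planar Schwarzschild--AdS space of any boundary dimension $d\geq3$ we construct real smooth solutions of the $\phi^3$ and $\phi^4$ field equations which vanish to infinite order on the whole conformal boundary, for all time, and are nonzero arbitrarily close to each of its points. Uniqueness fails for every analytic potential that is not quadratic. For $d\geq5$ we also find Yang--Mills fields with nonzero curvature whose boundary connection and current both vanish. The equations are the usual analytic ones, with no coefficient adjusted to the solution. The same construction shows that Holmgren's uniqueness theorem fails at the zero solution of $\Box\phi=\pm\phi^3$ in four-dimensional Minkowski space.
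\end{abstract}

\tableofcontents

\section{Introduction}

The classical holographic dictionary attaches two boundary fields to a solution on an asymptotically AdS space: the leading and the subleading coefficient of its near-boundary expansion \cite{FG,dHSS}. Grigoriev and Markov \cite{GM} organised these coefficients into a gauge theory on the boundary. They gave a recursive calculus for its equations, both for gravity and for scalar and Yang--Mills (YM) fields on a gravitational background; see \cite{DGM} for the Lagrangian counterpart. This boundary theory describes formal solutions. To regard it as a description of the bulk one needs to know that two actual solutions with the same boundary data agree near the boundary.

This is a problem of unique continuation. For Einstein metrics the answer is positive in Riemannian signature \cite{AH,Biq} and in the stationary case \cite{CD}. In Lorentzian signature it is positive for wave equations \cite{HS1,CS} and for the vacuum Einstein equations \cite{HS2} under a null convexity condition on the boundary. That condition fails when the boundary is Minkowski space. For linear wave equations, uniqueness across a timelike hypersurface needs no convexity if the coefficients are analytic, by Holmgren's theorem, or merely analytic in time \cite{Tat,RZ}. For analytic semilinear equations there are global results under a geometric control condition \cite{LL}.

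The known counterexamples for wave equations are linear. They go back to Kumano-go \cite{Kum} and Alinhac and Baouendi \cite{AB}, and were extended to AdS boundaries by Guisset and Shao \cite{GS}, whose work is the closest to ours. In these constructions one first builds a function $u$ and then defines a non-analytic lower-order coefficient so that $u$ becomes a solution, essentially by dividing $\Box u$ by $u$. A prescribed field equation does not leave this freedom. M\'etivier \cite{Met} showed that Holmgren's theorem fails for certain nonlinear analytic systems designed for the purpose. To our knowledge, it has remained open whether it fails for the nonlinear Klein--Gordon or YM equations, either at an AdS boundary or in flat space.

We show that it does. Our background is the planar Schwarzschild--AdS space with boundary dimension $d\geq3$. As in \cite{GM}, matter does not source gravity. If the potential of a scalar field has a cubic or a quartic term, there is a nonzero solution whose entire boundary expansion vanishes. For any other non-quadratic analytic potential with mass above the Breitenlohner--Freedman bound, there are two different solutions with the same expansion (Theorem~\ref{thm:scalar}). For $d\geq5$ and any compact non-abelian gauge algebra, there is a YM field with nonzero curvature which induces the trivial solution of the boundary theory (Theorem~\ref{thm:YM}). In Minkowski space the cubic wave equation has a smooth solution which vanishes on one side of an analytic timelike hypersurface and not on the other (Theorem~\ref{thm:Mink}).

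The mechanism is as follows. The background carries standing waves which turn back at any prescribed small distance from the boundary and reach it only through exponentially small tails. Their role in bulk reconstruction was pointed out in \cite{LR}. As in \cite{AB,GS}, we superpose infinitely many waves accumulating at the boundary. Each Fourier mode of the equation then has at most one scalar obstruction to being solvable with rapid decay at the boundary and a uniform bound. To each obstructed mode we assign a pair of waves of much higher frequency whose nonlinear product has exactly the frequency of that mode. One amplitude in the pair is used to cancel the obstruction. The new waves create new obstructions, which are cancelled by pairs still closer to the boundary, and a contraction argument finds all amplitudes at once. Cancelling a slow error by a product of fast oscillations is an idea familiar from convex integration \cite{Nash,DS}. Here the tails are so small that the limit is smooth.

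The paper is organized as follows. Section~\ref{sec:prelim} introduces a model equation covering all our examples and states the main theorem. Section~\ref{sec:linear} identifies the obstructions. Section~\ref{sec:waves} constructs the pairs of waves, and Section~\ref{sec:nonlinear} completes the proof. The applications are in Section~\ref{sec:fields}. The only external result used in the proof is the Airy approximation at a turning point, which is recalled in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Background and boundary data}

The planar Schwarzschild--AdS metric is the Einstein metric
\begin{equation}\label{brane}
g=z^{-2}\bigl(-f\,dt^2+f^{-1}dz^2+dy_1^2+\dots+dy_{d-1}^2\bigr),\qquad f=1-z^d .
\end{equation}
Its conformal boundary is $z=0$. A \emph{collar} is a region $0<z<z_1$. We write $\phi=O(z^\infty)$ if $\phi$ extends smoothly to $z=0$ and all its derivatives vanish there. Two fields which differ by $O(z^\infty)$ have the same near-boundary expansion, and hence the same leading and subleading values.

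\subsection{Model equation}

Let $(t,y_1,y_2)\in\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ and $\Delta_y=\partial_{y_1}^2+\partial_{y_2}^2$. For small $x>0$ consider
\begin{equation}\label{model}
\varrho^{-1}\partial_x(\varrho\,\partial_x\phi)+\Delta_y\phi-h(x)\,\partial_t^2\phi=\cN(x,\phi).
\end{equation}
We make the following assumptions.
\begin{enumerate}
\item[(H1)] $h=1+x^m\tilde h(x)$ and $\varrho=x^a\tilde\varrho(x)$. Here $m\geq1$ is an integer, $a\in\mathbb R$, and $\tilde h,\tilde\varrho$ are smooth and positive up to $x=0$. Moreover $h''\geq0$.
\item[(H2)] $\cN$ is real for real $\phi$, smooth for $x>0$, and holomorphic in a fixed disc around $\phi=0$. On this disc $\cN$ and each of its $x$-derivatives is bounded by a power of $1/x$.
\item[(H3)] $\cN=q(x)\phi+b(x)\phi^p+O(\phi^{p+1})$ with $p\in\{2,3\}$ and $q=O(x^{-2})$. As $x\to0$, $b$ is asymptotic to a nonzero multiple of a real power of $x$.
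\end{enumerate}

\begin{theorem}\label{thm:main}
Under {\rm(H1)--(H3)} there are $x_1>0$ and a real smooth solution $\phi$ of \eqref{model} on $(0,x_1)\times\mathbb T^3$ such that $\phi=O(x^\infty)$ and $\phi$ does not vanish identically near any point of $\{0\}\times\mathbb T^3$.
\end{theorem}

\subsection{Change of variables and conventions}

Set $s=1/x$, $\phi=x\varrho^{-1/2}w$ and $H(s)=h(1/s)$. Since $\partial_x^2(xw)=x^{-3}\partial_s^2w$, equation \eqref{model} becomes
\begin{equation}\label{eq}
Pw=\beta(s)w^p+R(s,w),\qquad P=\partial_s^2+s^{-4}\bigl(\Delta_y-H(s)\partial_t^2\bigr)-r(s).
\end{equation}
As $s\to\infty$ we have $-H'\asymp s^{-m-1}$ and
\begin{equation}\label{coeff}
r=O(s^{-2}),\qquad s^{-\gamma}\beta\to\beta_0\neq0,\qquad R=\sum_{l>p}\beta_l(s)w^l,\quad|\beta_l|\leq s^{Kl},
\end{equation}
for some real $\gamma$ and $K$. We solve \eqref{eq} for $s\geq s_0$, with $s_0$ large.

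Below, $C$, $c$ and $K$ are positive constants which may change from line to line. They depend only on the equation, and in particular not on $s_0$ or on any frequency. The symbol $o(1)$ denotes a quantity that tends to zero as $s_0\to\infty$, uniformly in all frequencies.

For $\xi=(\omega,k)\in\mathbb Z\times\mathbb Z^2$ put $e_\xi=e^{i(\omega t+k\cdot y)}$ and write $w=\sum w_\xi(s)e_\xi$. On $w_\xi$ the operator $P$ acts as
\begin{equation}
P_\xi=\partial_s^2-U_\xi-r,\qquad U_\xi(s)=s^{-4}\bigl(|k|^2-H(s)\omega^2\bigr).
\end{equation}

\section{Linear modes}\label{sec:linear}

In this section $\xi$ is fixed and $U=U_\xi$. We want to invert $P_\xi$ on functions decaying like $e^{-3s/2}$, with a bound independent of $\xi$.

\subsection{Tunnelling frequencies}

\begin{definition}
The frequency $\xi$ is \emph{tunnelling} if $U(s)>9/4$ for some $s>s_0$.
\end{definition}

The function $|k|^2-h(x)\omega^2-\frac94x^{-4}$ is concave in $x$. So for a tunnelling frequency the set of such $s$ is a bounded interval, which we write as $(s_-,s_+-1)$. Since $s^4U$ is nondecreasing,
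\begin{equation}\label{Upos}
U>0\ \text{ on }[s_-,\infty),\qquad U\geq\tfrac94-Cs_0^{-1}\ \text{ on }[s_-,s_++5].
\end{equation}
For every $\xi$, tunnelling or not, the function $\nu=\max(9/4,-U)^{1/2}$ is nonincreasing.

\begin{lemma}\label{lem:energy}
Let $P_\xi v=F$ and $E=(|v|^2+|v'|^2/\nu^2)^{1/2}$. Almost everywhere on $\{U\leq9/4\}$,
\begin{equation}\label{energy}
-E'\leq\bigl(\tfrac32+|r|\bigr)E+|F|.
\end{equation}
Where $U\leq-9/4$, the term $\frac32$ can be omitted. Where $|U|\leq9/4$, the bound also holds for $+E'$.
\end{lemma}

\begin{proof}
We have
\[
(E^2)'=2(1+U\nu^{-2})\operatorname{Re}(\bar vv')+2\nu^{-2}\operatorname{Re}\bigl(\bar v'(F+rv)\bigr)-2\nu'\nu^{-3}|v'|^2 .
\]
The last term is nonnegative, and it vanishes where $|U|\leq9/4$. The first term vanishes where $U\leq-9/4$ and is at most $3E^2$ in absolute value where $|U|\leq9/4$. The middle term is at most $2E(|F|+|r|E)$ in absolute value.
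\end{proof}

\subsection{Right inverse and obstructions}

For a tunnelling frequency let $\psi$ solve $P_\xi\psi=0$ with $\psi(s_-)=0$ and $\psi'(s_-)=1$. By \eqref{Upos}, $\psi$ is positive and increasing on $(s_-,s_++5]$. Since $U+r\to0$ at infinity, $\psi$ and $\psi'$ grow more slowly than any exponential. Define the \emph{obstruction}
\begin{equation}
\ell_\xi(F)=\int_{s_-}^\infty\psi F\,ds .
\end{equation}

\begin{prop}\label{prop:inverse}
There are real linear operators $S_\xi=S_{-\xi}$, taking continuous functions to continuous functions, such that
\begin{equation}\label{Sbound}
\sup_{s\geq s_0}e^{3s/2}|S_\xi F|\leq C\int_{s_0}^\infty e^{3s/2}|F|\,ds
\end{equation}
whenever the right side is finite. The function $v=S_\xi F$ is a classical solution of $P_\xi v=F$ if $\xi$ is not tunnelling, or if $\xi$ is tunnelling and $\ell_\xi(F)=0$.
\end{prop}

\begin{proof}
If $\xi$ is not tunnelling, solve $P_\xi v=F$ with zero Cauchy data at $s'$ and let $s'\to\infty$. By \eqref{energy}, Gronwall's inequality and the integrability of $r$, the limit exists and satisfies
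\[
e^{3s/2}E(s)\leq C\int_s^\infty e^{3s'/2}|F(s')|\,ds'.
\]
If $\xi$ is tunnelling, use this construction on $[s_+,\infty)$.

On $[s_-,s_+]$ solve the Dirichlet problem with $v(s_-)=0$ and with the value $v(s_+)$ just found. Write $U+r=\hat U+\hat r$ with $\hat U=\max(U,9/4)$. The functions $U$ and $\hat U$ differ only on $[s_+-1,s_+]$, so $\int|\hat r|=o(1)$ by \eqref{Upos}. Suppose first that $\hat r=0$. The maximum principle, comparing with the constant potential $9/4$, gives
\[
|v(s)|\leq\frac13\int_{s_-}^{s_+}\Bigl(e^{-\frac32|s-s'|}-e^{-\frac32(s+s'-2s_-)}\Bigr)|F(s')|\,ds'
+\frac{\sinh\frac32(s-s_-)}{\sinh\frac32(s_+-s_-)}\,|v(s_+)| .
\]
The majorant vanishes at $s_-$, and $s_+-s_-\geq1$. Hence both $e^{3s/2}|v(s)|$ and $e^{3s_-/2}|v'(s_-)|$ are bounded by the right side of \eqref{Sbound}. A Neumann series restores $\hat r$ and preserves these bounds.

Finally, continue $v$ to $[s_0,s_-]$ as a solution, using \eqref{energy} once more. This proves \eqref{Sbound}. The function $v$ solves the equation except that $v'$ may jump at $s_+$. Green's identity gives
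\[
\ell_\xi(F)=\psi(s_+)\bigl(v'(s_+-0)-v'(s_++0)\bigr),
\]
so there is no jump when $\ell_\xi(F)=0$.
\end{proof}

\subsection{Location of the obstruction}

Put $\mu=p+\frac25$. For a tunnelling frequency choose a point $s_*=s_*(\xi)\in(s_-,s_+]$ at which $\psi e^{-\mu s}$ attains its maximum over $[s_-,s_+]$. The waves that cancel the obstruction will be placed there.

\begin{prop}\label{prop:location}
For every tunnelling frequency,
\begin{gather}
|\psi(s)|\leq C\psi(s_*)\,e^{\mu(s-s_*)}\qquad(s\geq s_-),\label{psibound}\\
s_*^2\leq|\xi|\leq Cs_*^{2+m/2}.\label{xibound}
\end{gather}
\end{prop}

\begin{proof}
On $[s_-,s_+]$, \eqref{psibound} holds by definition. On $(s_+-1,s_+]$ we have $U+r\leq3$, so $(\psi'/\psi)'\leq3-(\psi'/\psi)^2$. Therefore $\psi'/\psi\leq\sqrt3\coth\sqrt3$ at $s_+$. The last statement of Lemma~\ref{lem:energy} now gives $|\psi(s)|\leq C\psi(s_+)e^{3(s-s_+)/2}$ for $s\geq s_+$. This proves \eqref{psibound}.

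Let $\kappa^2=|k|^2-\omega^2$. From $U(s_+-1)=9/4$ we get $|\xi|\geq\kappa\geq\frac32(s_+-1)^2\geq s_*^2$.

The concave function $|k|^2-h(x)\omega^2$ equals $\kappa^2$ at $x=0$ and is positive at $x=1/s_*$. Thus it is at least $\kappa^2/2$ for $s\geq2s_*$, and $U\geq\kappa^2/(162s_*^4)$ on $[2s_*,3s_*]$. Suppose this lower bound exceeds $65$. Then $3s_*<s_+$ and $\psi''\geq64\psi$ on $[2s_*,3s_*]$, so $\psi(3s_*)\geq\psi(s_*)\cosh(8s_*)$. Since $2\mu<7$, this contradicts the choice of $s_*$. Hence $\kappa\leq Cs_*^2$. Finally, $U(s_*)>0$ gives $\omega^2(H(s_*)-1)\leq\kappa^2$, so $|\omega|\leq Cs_*^{2+m/2}$. As $|k|^2=\kappa^2+\omega^2$, \eqref{xibound} follows.
\end{proof}

\section{Resonant pairs of waves}\label{sec:waves}

\subsection{Frequencies}

Choose one member of each pair $\pm\xi$ of tunnelling frequencies. Call it $\xi_j$, where the \emph{label} $j$ is its position in a list of $\mathbb Z^3$ ordered by length, and put $s_j=s_*(\xi_j)$. By \eqref{xibound},
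\begin{equation}\label{labels}
s_0^2\leq s_j^2\leq|\xi_j|\leq j\leq s_j^K .
\end{equation}
In particular, at most $n^K$ labels have $s_j\leq n$. There are infinitely many labels, because $(0,k)$ is tunnelling for large $|k|$.

\begin{lemma}\label{lem:separation}
There are integers $\lambda_j\in[j^{m+10},2j^{m+10}]$ such that
\begin{equation}\label{separation}
\Bigl|\sum_{j\leq J}n_j\lambda_j\Bigr|\geq J^{m+4}
\end{equation}
for all integers $n_j$ with $n_J\neq0$ and $\sum|n_j|\leq6$.
\end{lemma}

\begin{proof}
Choose the $\lambda_j$ in order. At step $J$ there are at most $CJ^5$ conditions, and each excludes at most $2J^{m+4}+1$ values. Since $J\geq s_0^2$ is large, an admissible value remains.
\end{proof}

For the rest of this section fix a label and omit it, writing $\xi=(\omega,k)$, $\lambda$ and $s_*$. Note that $s_*^{2m+20}\leq\lambda\leq s_*^K$.

Let $\eta=H(s_*+1)$. By \eqref{Upos}, $|k|^2>\eta\omega^2$. Hence there is a unit vector $n\in\mathbb R^2$ with $n\cdot k=\sqrt\eta\,\omega$. This is the step that needs two spatial directions along the boundary. Let $k_1\in\mathbb Z^2$ be a lattice point nearest to $\lambda\sqrt\eta\,n$, and define
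\begin{equation}
\Xi^1=(\omega_1,k_1)=(\lambda,k_1),\qquad\Xi^2=(\omega_2,k_2)=(p-1)\Xi^1+\xi .
\end{equation}
Up to rounding, $\Xi^1$ is null and orthogonal to $\xi$ at $s=s_*+1$.

Put $\eta_i=|k_i|^2/\omega_i^2$. Then $\eta_1=\eta+O(\lambda^{-1})$ and $k_1\cdot k-\eta_1\lambda\omega=O(|\xi|)$. Expanding $|k_2|^2-\eta_1\omega_2^2$ therefore gives
\begin{equation}\label{eta}
\eta_2-\eta_1=O(|\xi|^2\lambda^{-2}).
\end{equation}
The potential $U_{\Xi^i}=\omega_i^2s^{-4}(\eta_i-H(s))$ has a single zero $\tau_i=s_*+1+o(1)$, its turning point. Set
\[
\sigma_i=\tau_i-s,\qquad\theta_i(s)=\int_s^{\tau_i}(-U_{\Xi^i})^{1/2}\,ds'\quad(s\leq\tau_i).
\]

\subsection{Profiles}

\begin{lemma}\label{lem:airy}
There are real smooth functions $W_1,W_2$ on $[s_0,\infty)$, vanishing for $s\geq s_*+4$, with the following properties.
\begin{enumerate}
\item[(a)] $|W_i|\leq s_*^K$ and $|P_{\Xi^i}W_i|\leq e^{-s_*^2}$ everywhere.
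\item[(b)] $|W_i|\leq C|\sigma_i|^{-1/4}$ for $\sigma_i\leq2s_*^{1/4}$.
\item[(c)] For each fixed $\varepsilon>0$ we have $W_i=o(1)$ uniformly for $\sigma_i\leq-\varepsilon$, and
\[
W_i=\sigma_i^{-1/4}\bigl(\cos(\theta_i-\tfrac\pi4)+o(1)\bigr)\quad\text{uniformly for }\varepsilon\leq\sigma_i\leq2s_*^{1/4}.
\]
\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{app}.

\subsection{Effect on the obstruction}

\begin{prop}\label{prop:overlap}
The number $I=\ell_\xi(\beta W_1^{p-1}W_2)$ satisfies $|I|\geq c\,s_*^\gamma\,\psi(s_*)$.
\end{prop}

\begin{proof}
Write $\sigma=\sigma_1$, so that $\sigma_2=\sigma+o(1)$, and fix $\varepsilon\in(0,\frac14)$.

We first show that the two phases are locked. We have $\theta_i=\omega_i\Phi(s,\eta_i)$, where
\[
\Phi(s,\eta')=\int_s^\infty (s')^{-2}\bigl(H(s')-\eta'\bigr)_+^{1/2}\,ds'.
\]
Let $\varepsilon\leq\sigma\leq s_*^{1/4}$ and let $\eta'$ lie between $\eta_1$ and $\eta_2$. Since $-H'\asymp s_*^{-m-1}$ on the range of integration,
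\[
|\Phi|\leq Cs_*^{-(m+5)/2+3/8},\qquad|\partial_{\eta'}\Phi|\leq Cs_*^{m/2}.
\]
By \eqref{xibound} and \eqref{eta},
\begin{equation}\label{locking}
\begin{split}
\theta_2-(p-1)\theta_1&=\omega\,\Phi(s,\eta_1)+\omega_2\bigl(\Phi(s,\eta_2)-\Phi(s,\eta_1)\bigr)\\
&=O(s_*^{-1/8})+O(\lambda^{-1}s_*^{3m/2+4})=o(1).
\end{split}
\end{equation}

Next put $\hat\psi=\psi/\psi(s_*)$, extended by zero to $s<s_-$. For $s\leq s_*+4$ this function is nonnegative and nondecreasing, and $\hat\psi\leq Ce^{-\mu\sigma}$ by \eqref{psibound}. Also $\hat\psi\geq1$ on $[s_*,s_*+4]$. We split the integral
\[
\frac{I}{\beta_0s_*^\gamma\psi(s_*)}=\int\hat\psi\,\frac{\beta}{\beta_0s_*^\gamma}\,W_1^{p-1}W_2\,ds
\]
into three parts.

The region $\sigma\geq s_*^{1/4}$ contributes $o(1)$, by Lemma~\ref{lem:airy}(a) and the decay of $\hat\psi$. On the rest of the support, $\beta/(\beta_0s_*^\gamma)=1+o(1)$.

The region $\sigma\leq\varepsilon$ contributes $O(\varepsilon^{1/4})+o(1)$. This follows from Lemma~\ref{lem:airy}(b),(c) and H\"older's inequality, because $p\leq3$.

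In the remaining region, Lemma~\ref{lem:airy}(c) and \eqref{locking} give
\[
W_1^{p-1}W_2=\sigma^{-p/4}\Bigl(\cos^{p-1}\bigl(\theta_1-\tfrac\pi4\bigr)\cos\bigl((p-1)\theta_1-\tfrac\pi4\bigr)+o(1)\Bigr).
\]
This trigonometric polynomial in $\theta_1$ has mean $M_2=1/2$ for $p=2$ and $M_3=\sqrt2/8$ for $p=3$. Its other harmonics contribute $o(1)$ by the second mean value theorem. Indeed, $\hat\psi\,\sigma^{-p/4}/|\theta_1'|$ is monotone, and $|\theta_1'|\geq c\,\varepsilon^{1/2}\lambda s_*^{-(m+5)/2}$.

The whole integral is therefore at least
\[
M_p\int_{1/4}^{1/2}\sigma^{-p/4}\,d\sigma-C\varepsilon^{1/4}-o(1).
\]
Choose $\varepsilon$ small and then $s_0$ large.
\end{proof}

\section{Nonlinear problem}\label{sec:nonlinear}

\subsection{Ansatz}

We restore the labels and set $a_j=e^{-21s_j/20}$. For a sequence $\mathbf c=(c_j)$ of complex numbers with $|c_j|\leq1$ define
\begin{equation}\label{Z}
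Z=\sum_ja_j\bigl(W_{j,1}\,e_{\Xi_j^1}+c_jW_{j,2}\,e_{\Xi_j^2}\bigr)+\text{complex conjugate}.
\end{equation}
We look for a solution of the form $w=Z+v$. Equation \eqref{eq} becomes
\begin{equation}\label{F}
Pv=F,\qquad F=\beta Z^p+G,\qquad G=\beta\bigl((Z+v)^p-Z^p\bigr)+R(s,Z+v)-PZ .
\end{equation}

\begin{lemma}\label{lem:products}
For every label $j$,
\[
(Z^p)_{\xi_j}=p\,a_j^p\,c_j\,W_{j,1}^{p-1}W_{j,2}+T_j ,
\]
where $T_j$ is a sum of products which all vanish for $s\geq s_j/4$.
\end{lemma}

\begin{proof}
Consider a product of $p$ terms of \eqref{Z}. Let $u_i$ and $u_i'$ count its factors of frequency $\pm\Xi_i^1$ and $\pm\Xi_i^2$, with signs, and put $n_i=u_i+(p-1)u_i'$. The product has frequency $\sum_i(n_i\Xi_i^1+u_i'\xi_i)$, and $\sum|n_i|\leq6$. Suppose this frequency is $\xi_j$.

If $n_i=0$ and $u_i'\neq0$ for some $i$, then $u_i'=\pm1$ and $u_i=\mp(p-1)$. This uses all $p$ factors, and the frequency is $\pm\xi_i$. So $i=j$, the upper sign holds, and we obtain the displayed term.

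Otherwise $u_i'\neq0$ implies $n_i\neq0$. Since $\xi_j\neq0$, there is a largest label $J$ with $n_J\neq0$. By \eqref{labels} and \eqref{separation}, $|\xi_j|\geq J^{m+4}-pJ$. Then \eqref{xibound} gives $s_j\geq cJ^2$. On the other hand, the product has a factor with label $J$, so it vanishes for $s\geq s_J+4$. Since $J$ is large, $s_J+4\leq J^{1/2}+4\leq s_j/4$.
\end{proof}

\subsection{Contraction}

As $|\Xi_j^i|\leq s_j^K$, we can fix $\alpha\in(0,1)$ such that $|\Xi_j^i|^\alpha\leq s_j^{1/2}$ for all $i,j$. Define
\[
\|w\|_\delta=\sum_{\xi\in\mathbb Z^3}e^{|\xi|^\alpha}\sup_{s\geq s_0}e^{\delta s}|w_\xi(s)| .
\]
These norms satisfy
\begin{equation}\label{algebra}
\|w\tilde w\|_{\delta+\tilde\delta}\leq\|w\|_\delta\|\tilde w\|_{\tilde\delta},\qquad
\|s^Kw\|_{\tilde\delta}\leq o(1)\,\|w\|_\delta\quad\text{for fixed }\tilde\delta<\delta .
\end{equation}
Let $\mathcal B$ be the set of pairs $(v,\mathbf c)$ with $v$ real and continuous, $\|v\|_{3/2}\leq1$ and $\sup|c_j|\leq1$. It is a complete metric space. For a quantity depending on $(v,\mathbf c)$ we write $\|\cdot\|\preceq M$ if both its norm and its Lipschitz constant on $\mathcal B$, in that norm, are at most $M$.

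By Lemma~\ref{lem:airy}(a), the terms of \eqref{Z} with label $j$ have $\|\cdot\|_1$-norm at most $s_j^K\exp(s_j^{1/2}-s_j/20)$. Since at most $n^K$ labels have $s_j\leq n$, the sum of these norms is $o(1)$. The same argument applies to $PZ$. Thus
\[
\|Z\|_1\preceq o(1),\qquad\|PZ\|_4\preceq o(1).
\]
Each monomial of $(Z+v)^p-Z^p$ contains a factor $v$, so $\|(Z+v)^p-Z^p\|_{p+1/2}\preceq C$. Also $\|s^K(Z+v)\|_{9/10}\preceq o(1)$, so the series for $R$ converges and $\|R\|_{9(p+1)/10}\preceq o(1)$. Since $p\leq3$, \eqref{algebra} gives
\begin{equation}\label{Gbound}
\|G\|_{\mu+1/20}\preceq o(1),\qquad\|F\|_{7/4}\preceq o(1).
\end{equation}
Let $SF=\sum_\xi(S_\xi F_\xi)e_\xi$. This function is real, and Proposition~\ref{prop:inverse} gives
\begin{equation}\label{first}
\|SF\|_{3/2}\preceq o(1).
\end{equation}

We turn to the obstructions. By Lemma~\ref{lem:products},
\begin{equation}\label{obstruction}
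\ell_{\xi_j}(F_{\xi_j})=p\,a_j^pI_j\,c_j+\cE_j,\qquad\cE_j=\ell_{\xi_j}(\beta T_j+G_{\xi_j}).
\end{equation}
Write $\psi_j$ for the function $\psi$ belonging to $\xi_j$. By \eqref{psibound} and \eqref{Gbound},
\[
|\ell_{\xi_j}(G_{\xi_j})|\preceq C\psi_j(s_j)e^{-\mu s_j}.
\]
The termwise bound on $Z$ gives $\sup_s e^{ps}|T_j|\preceq C$. Moreover $T_j$ vanishes for $s\geq s_j/4$, and $\mu-p=\frac25$. Hence
\[
|\ell_{\xi_j}(\beta T_j)|\preceq\psi_j(s_j)\,s_j^K\,e^{-\mu s_j+s_j/10}.
\]
Together these give $|\cE_j|\preceq\psi_j(s_j)\,s_j^K\,e^{-(p+3/10)s_j}$. On the other hand, $a_j^p\geq e^{-(p+3/20)s_j}$. Proposition~\ref{prop:overlap} now yields
\begin{equation}\label{second}
\Bigl|\frac{\cE_j}{p\,a_j^pI_j}\Bigr|\preceq s_j^K\,e^{-3s_j/20}=o(1).
\end{equation}

By \eqref{first} and \eqref{second}, for large $s_0$ the map
\[
(v,\mathbf c)\longmapsto\Bigl(SF,\ \bigl(-\cE_j/(p\,a_j^pI_j)\bigr)_j\Bigr)
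\]
is a contraction of $\mathcal B$ into itself. At its fixed point all the obstructions \eqref{obstruction} vanish. So do those at $-\xi_j$, which are their complex conjugates. By Proposition~\ref{prop:inverse}, $P_\xi v_\xi=F_\xi$ for every $\xi$. Thus the real function $w=Z+v$ solves \eqref{eq}, and $\|w\|_1<\infty$.

\subsection{Smoothness and support}

From now on $s_0$ is fixed. Since $\|w\|_1<\infty$, all $(t,y)$-derivatives of $w$ are $O(e^{-s})$. By the equation the same holds for $\partial_s^2w$ up to powers of $s$, and then for $\partial_sw$ by interpolation. Differentiating the equation and using (H1) and (H2), we find by induction that $w$ is smooth and that each derivative is bounded by a power of $s$ times $e^{-s}$. Hence $\phi=x\varrho^{-1/2}w$ is $O(x^\infty)$.

It remains to show that $\phi$ is nonzero near every boundary point. Let $\chi\in C^\infty(\mathbb T^3)$ have integral $1$ and arbitrarily small support. By Lemma~\ref{lem:airy}(c), for each label $j$ there is $s\in[s_j,s_j+1]$ with $|W_{j,1}(s)|\geq1/2$. At this $s$ consider
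\[
\int_{\mathbb T^3}w\,\chi\,e_{-\Xi_j^1}\,dt\,dy .
\]
The wave of frequency $\Xi_j^1$ in \eqref{Z} contributes $a_jW_{j,1}(s)$, and $v$ contributes $O(e^{-3s_j/2})$.

Every other wave present at $s$ has a label $i$ with $s_i\geq s_j-4$, so the absolute values of these waves sum to at most $s_j^Ka_j$. By \eqref{labels} and \eqref{separation}, their frequencies differ from $\Xi_j^1$ by at least $s_j^2$. The Fourier coefficients of $\chi$ decay faster than any power, so these waves contribute $O(a_j/s_j)$.

The integral is therefore nonzero for all large $j$. Since $s_j\to\infty$, this proves Theorem~\ref{thm:main}.\qed

\section{Boundary data of (gauge) fields}\label{sec:fields}

On the background \eqref{brane} put $x=\int_0^zf^{-1/2}dz$ and $h=1/f$. Then $h=1+x^d+O(x^{2d})$ is smooth and convex near $x=0$, so it satisfies (H1) with $m=d$. All fields below are periodic in $t,y_1,y_2$ and independent of the other $y_i$.

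\subsection{Scalar field}

\begin{theorem}\label{thm:scalar}
Let $d\geq3$, and let $V$ be real-analytic near $0$ with $V'(0)=0$. Consider the equation $\Box_g\phi=V'(\phi)$ on the background \eqref{brane}.
\begin{enumerate}
\item If $V'''(0)\neq0$ or $V''''(0)\neq0$, there is a real smooth solution $\phi$ on a collar which is $O(z^\infty)$ and does not vanish identically near any boundary point.
\item If $V''(0)>-d^2/4$ and $V$ is not a polynomial of degree at most two, there are real smooth solutions $\phi_0(z)$ and $\phi$ on a collar whose difference has these two properties.
\end{enumerate}
\end{theorem}

\begin{proof}
For our fields
\[
\Box_g=z^{d+1}\partial_z\,z^{1-d}f\,\partial_z+z^2(\Delta_y-f^{-1}\partial_t^2).
\]
So the equation is \eqref{model} with $\varrho=z^{1-d}f^{1/2}$ and $\cN=z^{-2}V'(\phi)$. The first statement is then Theorem~\ref{thm:main}.

For the second, consider solutions depending on $z$ only. The linearised equation has a regular singular point at $z=0$, with exponents $\Delta>d/2$ and $d-\Delta$. Variation of constants from $z=0$ takes sources of size $O(z^{2\Delta})$ to solutions of the same size. The contraction principle on a short interval therefore gives a nonlinear solution $\phi_0$ with $z^{-\Delta}\phi_0\to1$. By the equation, its derivatives are bounded by powers of $1/z$.

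The difference $u=\phi-\phi_0$ must solve \eqref{model} with
\[
\cN(x,u)=z^{-2}\bigl(V'(\phi_0+u)-V'(\phi_0)\bigr).
\]
Since $V'''$ is analytic and not identically zero, $V'''(\phi_0)$ is asymptotic to a nonzero multiple of a power of $x$. Theorem~\ref{thm:main} applies with $p=2$.
\end{proof}

\begin{remark}
The interaction is essential. If $V$ has degree at most two, each Fourier coefficient of a periodic solution obeys a linear equation with a regular singular point at $z=0$. If it is $O(z^\infty)$, it vanishes.
\end{remark}

\subsection{Yang--Mills theory}

\begin{theorem}\label{thm:YM}
Let $d\geq5$, and let the gauge algebra be compact and non-abelian. On a collar of \eqref{brane} there is a smooth YM connection $A=O(z^\infty)$ whose curvature does not vanish identically near any boundary point.
\end{theorem}

\begin{proof}
Choose an $\mathfrak{su}(2)$ subalgebra with basis satisfying $[\mathsf t_1,\mathsf t_2]=\mathsf t_3$ and its cyclic permutations. Put
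\[
A=\phi(z,t,y_1,y_2)\,(\mathsf t_1\,dy_3+\mathsf t_2\,dy_4).
\]
The curvature is
\[
d\phi\wedge(\mathsf t_1\,dy_3+\mathsf t_2\,dy_4)+\phi^2\,\mathsf t_3\,dy_3\wedge dy_4 .
\]
The components of the YM equation along $z,t,y_1,y_2$ involve only $[\mathsf t_1,\mathsf t_1]$ and $[\mathsf t_2,\mathsf t_2]$, so they vanish. Those along $y_i$ with $i\geq5$ are trivial. The components along $y_3$ and $y_4$ both reduce to
\[
z^{d-3}\partial_z(z^{3-d}f\,\partial_z\phi)+\Delta_y\phi-f^{-1}\partial_t^2\phi=\phi^3 .
\]
This is \eqref{model} with $\varrho=z^{3-d}f^{1/2}$ and $p=3$. Take $\phi$ from Theorem~\ref{thm:main}. The curvature is nonzero wherever $\phi$ is.
\end{proof}

In the boundary theory of \cite{GM}, this connection and the trivial one give the same solution, with zero boundary connection and zero current. They are not gauge equivalent near any boundary point.

\subsection{Minkowski space}

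\begin{theorem}\label{thm:Mink}
Let $N$ be real-analytic near $0$, with $N(0)=0$ and with $N''(0)\neq0$ or $N'''(0)\neq0$. In Minkowski space with coordinates $(T,X,y_1,y_2)$, let $\Sigma$ be the timelike hypersurface $X=\sqrt{1+T^2}$. Near $\Sigma$ there is a real smooth solution of $\Box\phi=N(\phi)$ which vanishes for $X\geq\sqrt{1+T^2}$ and whose support contains $\Sigma$.
\end{theorem}

\begin{proof}
Put $(T,X)=(1-x)(\sinh t,\cosh t)$. The equation becomes \eqref{model} with $\varrho=1-x$, $h=(1-x)^{-2}$ and $m=1$. Extend the solution given by Theorem~\ref{thm:main} by zero to $x\leq0$.
\end{proof}

\section{Conclusions}

For interacting fields, passing from a smooth bulk solution to its boundary data loses information. This happens even when the background and the equations are analytic and the data are known on the whole boundary for all time. Symmetries of the data need not extend into the bulk either, since our solutions depend on time while their boundary data are static. Uniqueness for such fields therefore requires a further assumption, such as the convexity used in \cite{HS1,CS} or analyticity of the solution in time.

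Our solutions are constructed on a collar of a fixed background. We have not treated YM theory for $d=3,4$, nor the vacuum Einstein equations. Their nonlinearities contain derivatives, which the estimate \eqref{Sbound} does not recover. Their gauge constraints would also need a separate argument, because the usual proof that constraints propagate is itself a uniqueness theorem. Whether the Fefferman--Graham data always determine a vacuum metric near a timelike conformal boundary is not settled here.

\appendix

\section{Proof of Lemma~\ref{lem:airy}}\label{app}

We use the following form of the Airy approximation \cite[Ch.~11, Theorem~3.1]{Olv}. Let $\vartheta$ be real and continuous on a compact interval, let $\Lambda>0$, and put $\mathcal V=\int|\vartheta|\,|\zeta|^{-1/2}d\zeta$. Then $Y''=(\Lambda^2\zeta+\vartheta)Y$ has a real solution with
\begin{equation}\label{olver}
\bigl|Y-\operatorname{Ai}(\Lambda^{2/3}\zeta)\bigr|\leq C\bigl(e^{C\mathcal V/\Lambda}-1\bigr)\bigl(1+\Lambda^{2/3}|\zeta|\bigr)^{-1/4}e^{-\frac23\Lambda\zeta_+^{3/2}},
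\end{equation}
where $C$ is an absolute constant.

Omit the index $i$ and work on the interval $\tau-2s_*^{1/4}\leq s\leq s_*+5$, where the coefficients are defined if $s_0$ is large. Write
\[
U_\Xi=\Lambda^2(s-\tau)B(s),\qquad B(\tau)=1,\qquad\Lambda\asymp\lambda s_*^{-(m+5)/2}.
\]
Then $s_*^{10}\leq\Lambda\leq s_*^K$. By (H1), $H^{(l)}=O(s^{-m-l})$ for $l\geq1$, so $B^{(l)}=O(s_*^{-l})$ and $B=1+o(1)$. Define
\[
\zeta=(s-\tau)\Bigl(\frac32\int_0^1u^{1/2}B\bigl(\tau+u(s-\tau)\bigr)^{1/2}du\Bigr)^{2/3}.
\]
Then $\zeta(\zeta')^2=(s-\tau)B$ and $\zeta'=1+o(1)$, while $\zeta''$ and $\zeta'''$ are bounded. The substitution
\[
W=\pi^{1/2}\Lambda^{1/6}(\zeta')^{-1/2}\,Y(\zeta)
\]
turns $P_\Xi W=0$ into $Y''=(\Lambda^2\zeta+\vartheta)Y$ with $\vartheta$ bounded. Hence $\mathcal V/\Lambda=o(1)$.

Take the solution \eqref{olver}. We have $\theta=\frac23\Lambda|\zeta|^{3/2}$ for $s\leq\tau$, and
\[
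\operatorname{Ai}(-u)=\pi^{-1/2}u^{-1/4}\bigl(\cos(\tfrac23u^{3/2}-\tfrac\pi4)+O(u^{-3/2})\bigr),\qquad
|\operatorname{Ai}(u)|\leq C(1+|u|)^{-1/4}e^{-\frac23u_+^{3/2}},
\]
the first formula as $u\to+\infty$ and the second for all real $u$. These give (b) and (c). They also give $|W|\leq s_*^K$ on the whole interval, and $|W|\leq s_*^Ke^{-c\Lambda}$ on $[s_*+2,s_*+5]$. By the equation and interpolation, $W'$ obeys the same two bounds with a larger $K$.

Continue $W$ as a solution down to $s_0$. For $s\leq\tau-1$ we have $U_\Xi\leq-9/4$, so Lemma~\ref{lem:energy} preserves the bound $|W|\leq s_*^K$. Finally, multiply $W$ by a fixed smooth cutoff function of $s-s_*$, equal to $1$ for $s\leq s_*+3$ and to $0$ for $s\geq s_*+4$. This preserves (b) and (c), and gives $|P_\Xi W|\leq s_*^Ke^{-c\Lambda}\leq e^{-s_*^2}$, which proves (a).\qed

\end{document}
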